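\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}\def\C{\mathbb{C}}\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}\def\N{\mathbb{N}}\def\PP{\mathbb{P}^1}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cD{\mathcal{D}}
\def\cO{\mathcal{O}}\def\cT{\mathcal{T}}\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{On the differential nature of the univariate series counting small steps walks in the quadrant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Walks with small steps in the quadrant are counted by a series $Q(x,y,t)$, in which $t$ marks the length and $x,y$ the endpoint. Dreyfus, Elvey Price and Raschel, and independently Hardouin, proved that this series is not $D$-finite in $t$ when the group of the walk is infinite. Their theorem leaves open the nature of its specializations, such as the series $Q(1,1,t)$ counting all walks.

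In this paper, we determine for all non-negative weights and all $a,b\geq0$ whether $Q(a,b,t)$ is $D$-finite, and whether it is differentially algebraic. In genus one, it is $D$-finite if and only if the group is finite. When the group is infinite and $xy$ does not decouple, it is differentially transcendental, apart from explicit exceptions due to time reversal or to a symmetry of the model. In particular, $Q(1,1,t)$ is $D$-finite for none of the $56$ unweighted models with infinite group, and it is differentially transcendental for exactly $47$ of them.
\end{abstract}

\section{Introduction}

A \emph{weighted model} is a family of non-negative real numbers $d_{i,j}$ indexed by $\{-1,0,1\}^2$. Its \emph{steps} are the vectors of positive weight. It is \emph{unweighted} if $d_{0,0}=0$ and all steps have weight $1$. The weight of a walk is the product of the weights of its steps. Let $q_{i,j}(n)$ be the total weight of the walks of length $n$ that go from $(0,0)$ to $(i,j)$ inside $\N^2$, and let $Q(x,y,t)=\sum q_{i,j}(n)x^iy^jt^n$.

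We study the univariate series $Q(a,b,t)$ for real numbers $a,b\geq0$. They include the series $Q(1,1,t)$ of all walks, the series $Q(0,0,t)$ of excursions, and the series $Q(1,0,t)$ of walks ending on the horizontal axis. A function of $t$ is called
\begin{itemize}
\item \emph{$D$-finite} if it satisfies a non-trivial linear differential equation over $\C(t)$;
\item \emph{differentially algebraic} if it satisfies a non-trivial polynomial differential equation over $\C(t)$;
\item \emph{differentially transcendental} if it satisfies no such polynomial equation.
\end{itemize}
With the inventory $S(x,y)=\sum d_{i,j}x^iy^j$ and the kernel $K=xy(1-tS)$, one has \cite{BMM}
\begin{equation}\label{eq:kernel}
K(x,y)Q(x,y)=xy+F^1(x)+F^2(y),
\end{equation}
where $F^1(x)=K(x,0)Q(x,0)-K(0,0)Q(0,0)$, $F^2(y)=K(0,y)Q(0,y)$, and $t$ is omitted.

The nature of the trivariate series is known. Bousquet-M\'elou and Mishna \cite{BMM} found that $56$ of the $79$ unweighted models have an infinite group, and conjectured that these are not $D$-finite. For the variables $x,y$, this was proved in \cite{KR}, and with weights in \cite{EP}. For the variable $t$, the weighted case is due to Dreyfus, Elvey Price and Raschel \cite{DEPR} and to Hardouin \cite[Theorem 3.3]{Har}. When the group is infinite, $Q(x,y,t)$ is differentially algebraic exactly when $xy$ decouples \cite{BBMR,DHRS,HS,DH,Dre}. This happens for nine unweighted models.

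A differential equation in $t$ passes from $Q(x,y,t)$ to its specializations, but not conversely, and much less is known about them. The series $Q(1,1,t)$ is not $D$-finite for the five singular unweighted models \cite{MR,MM}. For the other $51$, the series $Q(0,0,t)$ is not $D$-finite, because its critical exponent is irrational \cite{BRS}. This argument reaches $Q(1,1,t)$ only for some drifts, and it does not apply to weights for which the exponent is rational; see also the recent work \cite{MPP}. To our knowledge, the $D$-finiteness of $Q(1,1,t)$ was undecided in general, and its differential transcendence was known for no model, not even the singular ones (see \cite{BDR}).

In this paper, we classify all the series $Q(a,b,t)$ with $a,b\geq0$ (see Theorem~\ref{thm:main} below). For a model of genus one with infinite group, \emph{none of them is $D$-finite}. Each instance of this statement implies the theorem of \cite{DEPR,Har} in the variable $t$, for non-negative weights. If moreover $xy$ does not decouple, \emph{they are differentially transcendental}, with two kinds of exceptions. The series $Q(0,0,t)$ is differentially algebraic when $1/(xy)$ decouples. For certain symmetric weighted models, so are the specializations at some points attached to the symmetry. For singular models, $Q(a,b,t)$ is differentially transcendental whenever $(a,b)\neq(0,0)$.

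The proof expands $Q(a,b,t)$, near a value of $t$ where the kernel curve degenerates, in powers of a function $p(t)$ with infinitely many branches. A differential equation must then hold with $p$ as an independent variable. A linear equation forces the expansion to be trivial. A polynomial one confines the poles of its coefficients to a discrete set, whereas small denominators produce poles that accumulate.

Several ideas come from earlier work. Expansions at the critical point were obtained for two decoupled models in \cite{ENR}, by the Jacobi transformation. We use instead the factorization of the elliptic gamma function into double sine functions \cite{FV,Nar}. Looking at the poles of the coefficients is the test of Guttmann and Enting for $D$-finiteness (see \cite{Rec}). We extend it to non-linear equations by the classical device of linearizing the equation at a solution. That device was recently applied to Lambert series in \cite{WZ}, in a different way.

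Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:exp} establishes the expansion, Section~\ref{sec:DF} treats $D$-finiteness, and Section~\ref{sec:DA} treats differential algebraicity. Appendix~\ref{app} locates some special points on the kernel curve.

\section{Preliminaries on small steps walks}\label{sec:prelim}

We write $e(z)=\exp(2\pi iz)$ and $\N=\{0,1,\dots\}$.

\subsection{The kernel curve}
Put $S=A_{-1}(x)/y+A_0(x)+A_1(x)y=B_{-1}(y)/x+B_0(y)+B_1(y)x$. The \emph{kernel curve} $E\subset\PP\times\PP$ is defined over $\C(t)$ by $K=0$, and $E_t$ denotes its fiber at $t$. The \emph{group of the walk} is generated by the involutions $\iota_1,\iota_2$ of $E$ that preserve $x$ and $y$ respectively.

The \emph{base points} are $P_0,P_1$ above $x=\infty$, $Q_0,Q_1$ above $y=\infty$, $R_0,R_1$ above $x=0$, and $S_0,S_1$ above $y=0$. They do not depend on $t$. A \emph{corner weight} $d_{\pm1,\pm1}$ vanishes exactly when the corresponding point of $\{0,\infty\}^2$ lies on $E$. The \emph{reversed model} has inventory $S(1/x,1/y)$. It has the same series $Q(0,0,t)$.

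A model has \emph{genus one} if its steps lie in no closed half-plane bounded by a line through the origin. It is \emph{singular} if its steps satisfy $i+j\geq0$, with $d_{1,-1}d_{-1,1}>0$ and $d_{0,1}+d_{1,0}+d_{1,1}>0$. For all other models $Q$ is algebraic \cite[Section 2]{Dre}, and we discard them.

In genus one, $S$ has a unique minimum $(x_0,y_0)$ on $\R_{>0}^2$. We call the model \emph{normalized} if $(x_0,y_0)=(1,1)$ and $S(1,1)=1$. Rescaling $x,y,t$ reduces to this case.

\subsection{Decoupling}
A function on $E$ \emph{decouples} if it equals $f_1(x)+f_2(y)$, with $f_1,f_2$ rational over $\C(t)$.

\begin{prop}[\cite{DEPR}, and \cite{HS,Dre}]\label{prop:known}
Consider a model of genus one. If its group is finite, then $Q(x,y,t)$ satisfies a linear differential equation in $t$ over $\C(x,y,t)$. If $xy$ decouples, it satisfies a polynomial one.
\end{prop}

Such an equation specializes to $Q(a,b,t)$. Indeed, clear denominators, divide by the highest possible power of $x-a$, put $x=a$, and do the same with $y$.

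We use the following form of the criterion of \cite{DHRS,HS}. Polar parts are written in a local coordinate $\zeta$ such that $d\zeta$ is an invariant differential. To \emph{transport} a polar part $\pi(\zeta)$ from $w$ to $\iota_1w$ or $\iota_2w$ is to replace it with $-\pi(-\zeta)$. Transport preserves residues.

\begin{lemma}\label{lem:dec}
Assume that the genus is one and the group is infinite. Let $v$ be a function on $E$ whose poles are base points. Then $v$ decouples if and only if, in each orbit of the group, its polar parts transported to a common point add up to zero. If the orbit contains a fixed point of $\iota_1$ or $\iota_2$, one transports to that point and discards the even part.
\end{lemma}
\begin{proof}
A function of $x$ has polar parts $\pi(\zeta)$ at $w$ and $\pi(-\zeta)$ at $\iota_1w$. Here $\pi$ can be prescribed freely, except that it is even if $\iota_1w=w$. The same holds for $y$. So functions of $x$ or $y$ satisfy the condition. Conversely, under the condition, subtracting such functions removes all the poles of $v$.
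\end{proof}

\subsection{A test for differential transcendence}

\begin{lemma}\label{lem:test}
Let $\Omega$ be a connected Riemann surface on which $t$ is a local coordinate. Let $\theta,\gamma$ be holomorphic on $\Omega$, with $\gamma$ non-constant and nowhere zero, and let $\beta_1,\beta_2,\dots$ be meromorphic on $\Omega$. Let $D\Subset\Omega$ be a disk on whose closure $\im\gamma>0$, and let $\beta_0$ be a function on $D$ such that $\sum_{n\geq0}\beta_np^n$ is holomorphic on $D\times\{|p|<\varepsilon\}$. Assume that, for infinitely many $N\in\N$, the functions
\[ f_N=\sum_{n\geq0}\beta_np_N^n,\qquad p_N=e\bigl((\theta-N)/\gamma\bigr), \]
satisfy one and the same non-trivial polynomial differential equation over $\C(t)$. Then:
\begin{enumerate}
\item the union of the sets of poles of $\beta_1,\beta_2,\dots$ has no accumulation point in $\Omega$;
\item if the equation is linear, then $\beta_n=0$ for all $n\geq1$.
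\end{enumerate}
\end{lemma}
\begin{proof}
Extend $d/dt$ to two indeterminates $\nu,p$ by $\nu'=0$ and $p'=2\pi i((\theta-\nu)/\gamma)'p$. Substituting $\sum\beta_np^n$ in the equation gives a convergent series $\sum C_n(t,\nu)p^n$, where the $C_n$ are polynomials in $\nu$ of bounded degree. This series vanishes at $(\nu,p)=(N,p_N(t))$. For fixed $t\in D$, the numbers $p_N(t)$ tend to $0$ geometrically. The first non-zero polynomial $C_n(t,\cdot)$ would therefore tend to $0$ along a sequence of integers, which is impossible. Hence all the $C_n$ vanish.

Suppose that the equation is linear, of order $r$ and with leading coefficient $a_r$. The coefficient of $\nu^r$ in $C_n$ is then $a_r\beta_n(-2\pi in(1/\gamma)')^r$. This proves (2).

For (1), put $\nu=0$, so that $p'=\mu p$ with $\mu=2\pi i(\theta/\gamma)'$. The formal series $\sum\beta_np^n$ satisfies the equation, and so does its constant term $\beta_0$. Their difference $B=\sum_{n\geq1}\beta_np^n$ is therefore differentially algebraic over $\C(t)$. Choose a non-zero $P\in\C[t][Y_0,\dots,Y_r]$ of least total degree in the $Y_i$ such that $P(B,\dots,B^{(r)})=0$. This identity holds coefficientwise on $D$, hence on $\Omega$.

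By minimality, the values at $B$ of the derivatives $\partial P/\partial Y_i$ are not all zero. Write them as $\ell_ip^m+O(p^{m+1})$, with some $\ell_i\neq0$. For $n>m$, apply Taylor's formula at $\sum_{j<n}\beta_jp^j$ and extract the coefficient of $p^{n+m}$. This gives
\[ \sum_i\ell_i\Bigl(\frac{d}{dt}+n\mu\Bigr)^i\beta_n=\Pi_n, \]
where $\Pi_n$ is a polynomial in $t,\mu,\beta_1,\dots,\beta_{n-1}$ and their derivatives. The leading coefficient of this linear equation is the last non-zero $\ell_i$, which does not depend on $n$. By induction, every $\beta_n$ is holomorphic away from the zeros of that coefficient and the poles of $\beta_1,\dots,\beta_m,\ell_0,\dots,\ell_r$.
\end{proof}

The poles that we shall find lie at rational values of $\gamma$. Let $\cZ$ be a finite set of functions of $\gamma$, holomorphic near a compact real interval $I$. Call an element \emph{rational} if it equals $\alpha\gamma+\beta$ with $\alpha,\beta\in\Q$. A pair $(k,N)$ of coprime integers is \emph{admissible} for $\cZ$ if $\alpha k+\beta N\notin\Z$ for each rational element.

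\begin{lemma}\label{lem:adm}
\begin{enumerate}
\item If $\cZ$ has an admissible pair, then $I$ contains infinitely many reduced fractions $k/N$ such that $NZ(k/N)\notin\Z$ for all $Z\in\cZ$.
\item Consider the classes of the rational elements in $(\Q+\Q\gamma)/(\Z+\Z\gamma)$, and assume that none is zero. An admissible pair exists if they generate a cyclic group, or if there are at most two of them up to sign. If there are three, it exists unless they are the non-zero elements of a group $(\Z/2\Z)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Consider the coprime pairs that are congruent to the admissible one modulo a common denominator of the numbers $\alpha,\beta$. They satisfy the condition for the rational elements. In any subinterval, the number of these pairs with $0<N\leq X$ is at least a constant times $X^2$.

Let $Z$ be another element. Shrinking $I$, we may assume that $\im Z$ does not vanish, or that $Z$ is real and affine, or that $Z$ is real and $Z''$ does not vanish. The pairs with $NZ(k/N)\in\Z$ do not exist in the first case, and lie on a line in the second. In the third case, three such values of $k$ among $L$ consecutive integers give a non-degenerate lattice triangle, with vertices $(k,NZ(k/N))$ and area $O(L^3/N)$. This is impossible for large $N$. As $L$ is arbitrary, $Z$ excludes only $o(X^2)$ pairs.

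(2) Every character of the finite group generated by these classes is a power of $\alpha\gamma+\beta\mapsto e(\alpha k+\beta N)$ for some coprime $k,N$. So it suffices to find a character that is non-trivial on each class. A cyclic group has a faithful character. The dual group is not a union of two proper subgroups. It is a union of three only if they have index $2$ and their intersection has index $4$.
\end{proof}

\subsection{The double sine function}
For $\gamma>0$ and $0<\re\xi<1+\gamma$, put
\[ g(\xi)=\int\frac{e(s\xi)\,ds}{(1-e(s))(1-e(\gamma s))},\qquad\varphi(\xi)=\frac{e(\xi)}{1-e(\xi)}, \]
where the contour goes up the imaginary axis and passes just to the right of $0$. Up to normalization, $g$ is the logarithmic derivative of the double sine function. Its properties (1)--(4) below are classical \cite{Nar}.

\begin{lemma}\label{lem:sine}
The function $g$ extends meromorphically to $\xi\in\C$ and $\gamma\in\C\setminus\R_{\leq0}$, and the following hold.
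\begin{enumerate}
\item $g(\xi)-g(\xi+\gamma)=\varphi(\xi)$, and the poles of $g$ lie in $(-\N-\gamma\N)\cup(1+\gamma+\N+\gamma\N)$.
\item $g(\xi)-g(1+\gamma-\xi)$ is a polynomial of degree one in $\xi$.
\item For $\gamma$ near a positive number, $g$ decays exponentially as $\xi\to\infty$ in the sector $|\arg(\xi/i)|\leq\pi/4$.
\item For $\im\gamma>0$, one has $g=\cA+\cB$, where
\[ \cA(\xi)=\sum_{n\geq0}\varphi(\xi+n\gamma),\qquad\cB(\xi)=-\frac1\gamma\sum_{n\geq1}\varphi\Bigl(\frac{\xi-n}{\gamma}\Bigr)=\frac1\gamma\sum_{k\geq1}\frac{e(k\xi/\gamma)}{1-e(k/\gamma)}. \]
The last expression is valid when $|e(\xi/\gamma)|<1$.
\item Let $\xi(\gamma)$ be holomorphic at $0$, with $\xi(0)\in[0,1)$, and not identically a pole of $g$. Then each $g^{(d)}(\xi(\gamma))$ has polynomial growth as $\gamma\to0$ in the sector $|\arg\gamma|\leq2\pi/3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Summing the residues to the right of the contour gives (4), and also the equation in (1). This equation and rotations of the contour give the continuation and the poles. The substitution $s\mapsto-s$ shows that the difference in (2) is $2\pi i$ times the residue at $0$. For (3), bend the contour into two rays of directions $e^{\pm i\pi/8}$.

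For (5), property (1) allows us to replace $\xi$ with $\xi+M\gamma$, for a large integer $M$. Integrate along the line $s=\frac12+re^{i(\pi-\arg\gamma)/2}$, $r\in\R$. On this line $|1-e(s)|\geq c$ and $|1-e(\gamma s)|\geq c|\gamma|$ for some $c>0$. For $r>0$, the numerator is $O(e^{-c|\gamma|r})$, because $M$ is large. For $r<0$, the function $e(s\xi)/(1-e(s))$ is $O(e^{cr})$, because $\xi(0)<1$. Hence $g^{(d)}(\xi+M\gamma)=O(|\gamma|^{-d-2})$.
\end{proof}

\section{The generating series at the critical point}\label{sec:exp}

In this section the model is normalized, has genus one, and has an infinite group. We put $u=xy$.

\subsection{A formula on the kernel curve}\label{ss:unif}
The following facts hold for $0<t<1$; see \cite[Sections 1 and 2]{DR} and \cite[Lemmas 2.3 and 2.5]{EP}.

There are $\tau\in i\R_{>0}$ and $\gamma\in(0,1)$ such that $E_t\simeq\C/\Lambda$, where $\Lambda=\Z+\tau\Z$, and such that $\iota_1(z)=-z$ and $\iota_2(z)=\gamma-z$. In the notation of \cite{DR}, $\tau=\omega_1/\omega_2$, $\gamma=\omega_3/\omega_2$ and $z=\omega/\omega_2-1/2$. The branch points of $x$ are real, with $-1<a_1<a_2<1<a_3$ and $a_4\notin[-1,1]$. The function $x$ maps $[0,\tau/2]$ onto $[a_1,a_2]$, and it decreases from $a_1$ to $a_4$ in $\PP(\R)$ along $[0,1/2]$. The function $y$ is real on $\R$, and $|y(\gamma/2)|<1$. The points with $x,y>0$ form an oval, which is the image of $\tau/2+\R$.

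There are simple $\tau$-periodic curves $\Gamma,\Gamma'$ such that, from left to right,
\begin{equation}\label{eq:order}
-\Gamma<\Gamma'<\Gamma<\gamma-\Gamma'<1-\Gamma<1+\Gamma'.
\end{equation}
The set $\{|x|<1\}$ consists of the integer translates of the strip $\cO_x$ between $-\Gamma$ and $\Gamma$. The set $\{|y|<1\}$ consists of those of the strip $\cO_y$ between $\Gamma'$ and $\gamma-\Gamma'$. The functions $r_x=F^1(x(z))$ on $\cO_x$ and $r_y=F^2(y(z))$ on $\cO_y$ extend to $\tau$-periodic meromorphic functions on $\C$, with
\begin{equation}\label{eq:r}
r_x(-z)=r_x(z),\qquad r_y(\gamma-z)=r_y(z),\qquad r_x+r_y+u=0.
\end{equation}

We lift the poles of $u$ to the strip between $\Gamma$ and $1+\Gamma'$. The symbol $\sum\Res$ denotes the sum of the residues in $w$ at these lifts. Note that $\sum\Res u(w)=0$. Define
\[ G(\xi)=\sum_{m\geq0}g(\xi+m\tau)+\sum_{m\geq1}g(1+\gamma-\xi+m\tau),\qquad\Phi(z)=-2\pi i\sum\Res u(w)\bigl[G(w-z)+G(w+z)\bigr]. \]

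\begin{prop}\label{prop:formula}
The function $\Phi$ is $\tau$-periodic, and $r_x-\Phi$ does not depend on $z$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:sine}, $G(\xi+\tau)-G(\xi)$ is a polynomial of degree one. Since $\sum\Res u=0$, the even function $\Phi$ is $\tau$-periodic. Changing a lift by $\tau$ only adds a constant to it. Next,
\[ Z(\xi):=G(\xi)-G(\xi+\gamma)=\sum_{m\geq0}\varphi(\xi+m\tau)-\sum_{m\geq1}\varphi(m\tau-\xi) \]
satisfies $Z(\xi+1)=Z(\xi)$ and $Z(\xi+\tau)=Z(\xi)+1$. Its poles are simple, located on $\Lambda$, with residue $-1/(2\pi i)$. So $2\pi i\sum\Res u(w)Z(w-z)-u(z)$ is elliptic without poles, and
\[ \Phi(z)+u(z)=\text{constant}-2\pi i\sum\Res u(w)\bigl[G(w+\gamma-z)+G(w+z)\bigr]. \]
In particular, $\Phi+u$ is invariant under $z\mapsto\gamma-z$.

By \eqref{eq:order}, the translations by $1$ and $\gamma$ move $\Gamma$ and $\Gamma'$ to the right. A lift $w$ lies to the right of $\Gamma$, and $w-1$ lies to the left of $\Gamma'$. By Lemma~\ref{lem:sine}(1), the poles of $z\mapsto G(w+z)$ thus lie to the left of $-\Gamma$ or to the right of $\gamma-\Gamma'$. By symmetry, $\Phi$ is holomorphic on $\cO_x$ and $\Phi+u$ is holomorphic on $\cO_y$.

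It follows that $r_x-\Phi=-(r_y+\Phi+u)$ is holomorphic on $\cO_x\cup\cO_y$ and has periods $\gamma$ and $\tau$. This union contains the closed strip between $-\Gamma$ and $\gamma-\Gamma$, up to its left boundary, and so it meets every class modulo $\gamma$. Hence the function is constant.
\end{proof}

Fix $a,b\geq0$. For small $t>0$, the series $F^1$ converges on $|x|<a+1$. So there is a point $z_a$, in the component of $\{|x|<a+1\}$ containing $\cO_x$, with $x(z_a)=a$ and $r_x(z_a)=F^1(a)$. Define $z_b$ in the same way, with $y(z_b)=b$. By \eqref{eq:kernel} and Proposition~\ref{prop:formula},
\begin{equation}\label{eq:Qab}
K(a,b)Q(a,b)=ab+\Phi(z_a)-(\Phi+u)(z_b).
\end{equation}
The function $\Phi$ is meromorphic in $(z,t)$ for $t$ near $(0,1)$. We continue $z_a$, $z_b$ and \eqref{eq:Qab} towards $t=1$, along a path that follows $(0,1)$ and avoids the finitely many branch points of $z_a,z_b$.

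The factor $K(a,b)$ vanishes identically only if $a=b=d_{-1,-1}=0$. In that case we may assume by symmetry that $d_{-1,0}>0$. Then $x$ is a local parameter at the point $(0,0)$, whose lift to $\cO_x\cap\cO_y$ we call $z_0$. Moreover $F^1(x)=-t(d_{0,-1}x+d_{1,-1}x^2)Q(x,0)$. Therefore
\begin{equation}\label{eq:Q00}
Q(0,0)=-\frac{\Phi'(z_0)}{td_{0,-1}x'(z_0)}\ \text{ if }d_{0,-1}>0,\qquad Q(0,0)=-\frac{\Phi''(z_0)}{2td_{1,-1}x'(z_0)^2}\ \text{ otherwise.}
\end{equation}
In the second case $z_0$ is fixed by $\iota_2$.

\subsection{The expansion}
Put $T=\sqrt{1-t}$. A model of genus one is \emph{diagonal} if $d_{\pm1,0}=d_{0,\pm1}=0$. For such a model, $(x,y)\mapsto(-x,-y)$ preserves $u$ and $\Gamma$, and acts as the translation by $\tau/2$. For the rest of this section we then pass to the quotient curve: we replace $\tau$ with $\tau/2$, and move the origin to the former point $\tau/4$. Proposition~\ref{prop:formula} remains valid.

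\begin{lemma}\label{lem:tate}
The functions $\gamma$ and $\tau-\frac1{\pi i}\log T$ are holomorphic at $T=0$, where $\gamma>0$. Let $z$ be a point above $x=c$ or $y=c$, with $c\in[0,\infty]$. Modulo $\tau$, one has $z=\rho\tau+\hat z$ with $\hat z$ holomorphic at $T=0$, where $\rho=\frac12$ if $c=1$ and $\rho=0$ otherwise.
\end{lemma}
\begin{proof}
As $t\to1$, the positive oval shrinks to $(1,1)$. This point is a node of $E_1$, because the Hessian of $S$ is definite. On the shrinking oval, $\iota_1$ and $\iota_2$ tend to two distinct linear reflections, so $\gamma$ has a positive limit. Another singular point of $E_1$ requires $a_1=a_4$. It then lies above $|x|=1$, hence on the torus $|x|=|y|=1$. There, $S=1$ forces the model to be diagonal and the point to be $(-1,-1)$.

Thus the fiber has type $I_1$, or $I_2$ for a diagonal model, and the oval is the vanishing cycle. We apply Tate's uniformization \cite[Chapter V]{Sil}, with parameter $e(\tau)$ and coordinate $e(z)$. All our points are defined over the meromorphic germs in $T$, so each $e(z)$ is a power of $T$ times a unit. For $c=1$ the point lies on the oval. For $c\neq1$ it tends to a smooth point of $E_1$, and so does the origin if the model is not diagonal. For a diagonal model, $P_0+\tau/2=P_1=-P_0$ in the former coordinates. So the smooth points are at bounded distance from $\pm\tau/4$, and our convention gives the same conclusion.
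\end{proof}

We take the lifts of the base points with $\rho=0$, so that $P_1=1-P_0$ and $Q_1=1+\gamma-Q_0$. If $d_{1,1}=0$, we number them so that $P_0=Q_0$ is the point $(\infty,\infty)$. Put
\[ \cY=\begin{cases}\{P_0-Q_0,\ P_0+Q_0-1\}&\text{if }d_{1,1}>0,\\ \{2P_0-1\}&\text{if }d_{1,1}=0<d_{1,0}d_{0,1},\\ \emptyset&\text{otherwise.}\end{cases} \]
Here $\cY$ is a list, whose members may coincide. Put also $s_k=k/\gamma$ and $U_k=s_k^{2-|\cY|}\prod_{Y\in\cY}\sin(\pi s_kY)$.

\begin{lemma}\label{lem:U}
There is a non-zero meromorphic germ $c(T)$ such that, for all $k\geq1$,
\[ \sum\Res u(w)\cos\bigl(2\pi s_k(w-\tfrac12)\bigr)=\pm c\,U_k. \]
\end{lemma}
\begin{proof}
The cosine $\psi(w)$ is invariant under $w\mapsto1-w$ and $w\mapsto1+\gamma-w$.

Suppose that $d_{1,1}>0$. The poles of $u$ are simple, except possibly when $P_0=P_1$ or $Q_0=Q_1$. Such a pole is at most double, and $\psi'$ vanishes there. So the sum equals $c_1(\psi(P_0)-\psi(Q_0))$, where $c_1$ is the total residue of $u\,dz$ above $x=\infty$. Now $dz$ is proportional to $dx/\partial_yK$, and the trace of $xy\,dx/\partial_yK$ on the $x$-line is $-dx/(tA_1(x))$. Its residue at infinity is $1/(td_{1,1})$, so $c_1\neq0$.

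Suppose that $d_{1,1}=0$. Then $\psi$ takes the same value at all the poles, the residues add up to zero, and the only multiple pole is $P_0$. If $d_{1,0}d_{0,1}>0$, this pole is double, and the sum is a non-zero multiple of $\psi'(P_0)$. Otherwise it is triple and fixed by one of the two reflections. Then $\psi'(P_0)=0$, and the sum is a non-zero multiple of $\psi''(P_0)=\pm4\pi^2s_k^2$.
\end{proof}

Call $(a,b)$ \emph{mixed} if exactly one of $a,b$ equals $1$. By symmetry, we then assume that $a=1$. If $(a,b)$ is not mixed, $z_a$ and $z_b$ have the same $\rho$, and we put $\cX=\{\hat z_a-\hat z_b,\hat z_a+\hat z_b\}$. In the two cases of \eqref{eq:Q00}, we put instead $\cX=\{2z_0\}$ and $\cX=\emptyset$. Let $V_k=s_k^{2-|\cX|}\prod_{X\in\cX}\sin(\pi s_kX)$.

The coordinate $z-\frac12$ is the standard one for the reversed model. Hence, for $(a,b)=(0,0)$, reversal exchanges $\cX$ and $\cY$, up to signs and to $\gamma\Z$.

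By Lemma~\ref{lem:trop}(1), $\gamma$ is not constant. Let $m$ be the order of $\gamma-\gamma|_{T=0}$, and let $\Omega=\{0<|T|<\varepsilon,\ |\arg T|<\pi/2m\}$. Since $\gamma$ is real for real $T$, its imaginary part is positive on one of the two halves of $\Omega$, say $\Omega_+$.

\begin{prop}\label{prop:exp}
There are a non-zero meromorphic germ $c(T)$ and a meromorphic function $\beta_0$ on $\Omega_+$ with the following property. For each $N\in\N$, the function
\begin{equation}\label{eq:exp}
\beta_0+c\sum_{k\geq1}\frac{\pm U_k}{\sin\pi s_k}\,\frac{W_k}{1-p^{2k}},\qquad p=e\Bigl(\frac{\tau/2-N}{\gamma}\Bigr),
\end{equation}
is a meromorphic continuation of $Q(a,b,t)$ to $\Omega_+$. Here
\[ W_k=\begin{cases}V_k\,p^{2k(1-\rho)}&\text{if $(a,b)$ is not mixed},\\ \cos(2\pi s_k\hat z_a)\,p^k-\cos(2\pi s_k\hat z_b)\,p^{2k}&\text{if it is mixed}.\end{cases} \]
\end{prop}
\begin{proof}
Write $z=\rho\tau+\hat z$. If $\rho=\frac12$, replace $G(w-z)$ with $G(w-z+\tau)$. Since $\sum\Res u=0$, this changes $\Phi$ by a meromorphic germ in $T$. Then $\Phi$ is a series of derivatives of terms $g(\eta+n\tau/2)$, with $n\geq0$ and $\eta$ holomorphic in $(\hat z,T)$, whose coefficients are meromorphic in $T$.

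The terms with $n=0$, and the function $u$, are meromorphic in $(\hat z,T)$. By Lemma~\ref{lem:sine}(3), the other terms have a holomorphic sum as long as $\tau$ is large and $\arg\tau$ is close to $\pi/2$. We can therefore continue \eqref{eq:Qab} and \eqref{eq:Q00} along $N$ clockwise turns of a sufficiently small circle around $T=0$. The only effect is to replace $\tau$ with $\tau-2N$.

On $\Omega_+$, split each term with $n>0$ as $\cA+\cB$. The function $\cA$ is $1$-periodic, so its contribution does not depend on $N$. We put it in $\beta_0$, together with the meromorphic terms. Since $e(s_k\gamma)=1$, the contribution of $\cB$ to $\Phi(z)$ is
\[ -\frac{2\pi i}{\gamma}\sum_{k\geq1}\frac{2\cos(2\pi s_k\hat z)}{1-e(s_k)}\,\frac{p^{2k(1-\rho)}}{1-p^{2k}}\sum\Res u(w)\bigl[e(s_kw)+e(s_k(1-w))\bigr]. \]
The bracket equals $2e(s_k/2)\cos(2\pi s_k(w-\frac12))$. Now use Lemma~\ref{lem:U}, and substitute in \eqref{eq:Qab} or \eqref{eq:Q00}. This gives \eqref{eq:exp} near $T=0$. For a suitable $\varepsilon$, the series converges on all of $\Omega_+$ and for all $N$, because $|p|$ is small for $N=0$ and decreases with $N$.
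\end{proof}

Expand \eqref{eq:exp} as $\sum\beta_np^n$. For $n\geq1$, the coefficient $\beta_n$ is meromorphic on all of $\Omega$. Differential equations persist under continuation. Hence \emph{Lemma~\ref{lem:test} applies to any differential equation satisfied by $Q(a,b,t)$}, with $\theta=\tau/2$.

\section{$D$-finiteness and group of the walk}\label{sec:DF}

\begin{thm}\label{thm:DF}
For a model of genus one with infinite group, and for all $a,b\geq0$, the series $Q(a,b,t)$ is not $D$-finite.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:test}(2), it suffices to show that the first term of the sum in \eqref{eq:exp} is not zero.

Lemma~\ref{lem:strip}, applied to the reversed model, shows that no element of $\cY$ lies in $\gamma\Z$. So $U_1\neq0$. For $(a,b)=(0,0)$, the same lemma gives $V_1\neq0$. For any other pair that is not mixed, Lemma~\ref{lem:orbit} shows that a rational element $X$ of $\cX$ has $2X\in\gamma+\Z+2\gamma\Z$. Again $V_1\neq0$. In the mixed case, $\cos(2\pi\hat z_a/\gamma)=0$ would give $\hat z_a\in\Q\gamma$, contrary to Lemma~\ref{lem:orbit}(1).
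\end{proof}

\section{Differential algebraicity and decoupling}\label{sec:DA}

\subsection{Models of genus one}
Recall that $(x_0,y_0)$ is the minimum of $S$, and put $m_0=x_0y_0$. Call the model \emph{antidiagonally symmetric} if $S(m_0/y,m_0/x)=S(x,y)$, and \emph{centrally symmetric} if $S(x_0^2/x,y_0^2/y)=S(x,y)$. We consider the following conditions.
\begin{enumerate}
\item[(i)] The fraction $xy$ decouples.
\item[(ii)] The fraction $1/(xy)$ decouples, and $(a,b)=(0,0)$.
\item[(iii)] The fraction $xy+m_0^2/(xy)$ decouples, and one of the following holds:
\begin{itemize}
\item the model is antidiagonally symmetric, and $ab=m_0$;
\item the model is centrally symmetric, and $(a,b)=(x_0,y_0)$;
\item the model is centrally symmetric, $d_{1,1}=0$, and $(a,b)$ is $(x_0,0)$ or $(0,y_0)$.
\end{itemize}
\end{enumerate}
In this subsection the model is normalized and its group is infinite. The sign $\equiv$ denotes congruence modulo $\Lambda+\gamma\Z$. We put $\cZ_0=\{\gamma/2,(1+\gamma)/2\}$, whose admissible pairs are those with $N$ even.

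\begin{lemma}\label{lem:crit}
The series $Q(a,b,t)$ is differentially transcendental in each of the following cases.
\begin{enumerate}
\item The pair $(a,b)$ is not mixed, and $\cX\cup\cY$ has an admissible pair.
\item It is mixed, $\hat z_a$ is not rational, and $\cY$ has an admissible pair.
\item It is mixed, $\hat z_a$ is rational, and $\cY\cup\cZ_0$ has an admissible pair.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a compact real interval in $\Omega$ on which $\gamma$ is a coordinate and $c$ has no zero or pole. At a point where $\gamma$ is a reduced fraction $k/N$, we have $s_k=N$. So $\sin\pi s_k$ vanishes there, but $\sin\pi s_j$ does not for $0<j<k$.

In case (1), the coefficient of $p^{2k(1-\rho)}$ in \eqref{eq:exp} is $\pm cU_kV_k/\sin\pi s_k$, plus terms of index less than $k$. It has a pole as soon as $NZ\notin\Z$ for all $Z\in\cX\cup\cY$. Lemma~\ref{lem:adm}(1) provides infinitely many such points, and Lemma~\ref{lem:test}(1) concludes.

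In the mixed case, the coefficient of $p^k$ likewise has a pole if $U_k\cos(2\pi N\hat z_a)\neq0$. In case (2), apply Lemma~\ref{lem:adm}(1) to $\cY\cup\{4\hat z_a\}$. In case (3), Lemma~\ref{lem:orbit}(1) gives $2\hat z_a\in\frac12+\Z$, so the cosine is non-zero for even $N$.
\end{proof}

\begin{prop}\label{prop:nec}
Assume that $Q(a,b,t)$ is differentially algebraic, and that {\rm(i)} and {\rm(ii)} fail. Then {\rm(iii)} holds. Moreover, either $d_{1,-1}=d_{-1,1}=0$, or the model is centrally symmetric and $d_{1,1}=d_{-1,-1}=0$.
\end{prop}
\begin{proof}
\emph{Step 1: some corner weight vanishes.} Suppose not. By Lemma~\ref{lem:trop}(2), the pair $(1,2)$ is admissible for $\cY\cup\cZ_0$. It is also admissible for $\cX$ when $(a,b)$ is not mixed. Indeed, that lemma covers $(0,0)$ and the case $ab>0$, and in the remaining case $\cX$ has no rational element, by Lemma~\ref{lem:orbit}(2). This contradicts Lemma~\ref{lem:crit}. In particular, the model is not diagonal.

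No element of $\cY$ is $\equiv0$. Otherwise all the poles of $u$ would lie in one orbit, and if $d_{1,1}=0$ this orbit would contain a fixed point of $\iota_1$ or $\iota_2$. By the description of the poles in Lemma~\ref{lem:U}, and by Lemma~\ref{lem:dec}, $u$ would decouple.

\smallskip\emph{Step 2: $(a,b)\neq(0,0)$.} Suppose that $(a,b)=(0,0)$. Since (ii) fails, no element of $\cX$ is $\equiv0$ either. We show that $\cX\cup\cY$ has an admissible pair, which is a contradiction. By Lemma~\ref{lem:adm}(2), this is the case if it has at most two classes up to sign. So we may assume, after reversing the model if necessary, that $d_{1,1}>0$, and also that $\cX\neq\emptyset$.

If $d_{1,-1}=0$, the point $(\infty,0)$ gives $P_0\equiv\pm S_0$. If moreover $d_{1,0}d_{0,-1}=0$, this point is fixed by an involution. Then $2P_0\equiv2S_0\equiv0$, and each of $\cX,\cY$ has a single class up to sign. The corner $d_{-1,1}$ is treated in the same way.

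If $d_{1,-1}=d_{-1,1}=0$, then $P_0\equiv\pm S_0$ and $Q_0\equiv\pm R_0$. As $P_0\not\equiv\pm Q_0$, we have $d_{-1,-1}>0$, and $\cX,\cY$ have the same classes up to sign.

The remaining models are those of Lemma~\ref{lem:trop}(3) and (4). In the first case the classes generate a cyclic group, and in the second the pair $(1,2)$ is admissible.

\smallskip\emph{Step 3: $(a,b)$ is not mixed.} The list $\cX$ has a rational element, for otherwise Lemma~\ref{lem:crit}(1) would apply. Suppose that it has only one, $X$. By Lemma~\ref{lem:orbit}, $X\not\equiv0$, and $S$ is invariant under one of two maps $\sigma$.

If $\sigma=(ay/b,bx/a)$, then $\sigma$ sends $P_0$ to $Q_0$ or $Q_1$. So $\pm X\equiv P_0\pm Q_0$, and there are at most two classes, which is excluded. Hence $\sigma=(ab/y,ab/x)$. It fixes the minimum of $S$, so $ab=1$. By Lemma~\ref{lem:adm}(2), $\cY$ generates a group $(\Z/2\Z)^2$. Thus $d_{1,1}=d_{-1,-1}>0$.

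Suppose that exactly one of $d_{1,-1},d_{-1,1}$ vanishes, say the first. Then $d_{1,0}=d_{0,-1}$ is positive, as the genus is one. This contradicts Lemma~\ref{lem:trop}(3). So both corner weights vanish, and the equation $S=1/t$ is a decoupling of $d_{1,1}(xy+1/(xy))$. This gives (iii).

If both elements of $\cX$ are rational, Lemma~\ref{lem:orbit} shows that $a=b=1$ and that $\cX$ has the same classes as $\cZ_0$. We are then in the following situation:
\begin{equation}\label{eq:star}
\text{the model is centrally symmetric, and $\cY\cup\cZ_0$ has no admissible pair.}
\end{equation}
The symmetry exchanges the two points above $x=1$, so it is the translation by $2z_a$, that is, by $\frac12$. By Step 1 there are two cases.

If $d_{1,1}=d_{-1,-1}=0$, then $\cY=\{Y\}$. Neither $(1,0)$ nor $(1,2)$ is admissible, so $Y\equiv\frac12$. Hence the point $(0,0)$, which is $P_0+\frac12$, is $\equiv-P_0$. The double poles of $xy$ and $1/(xy)$ cancel after transport, and all the poles lie in one orbit. By Lemma~\ref{lem:dec}, $xy+1/(xy)$ decouples.

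If $d_{1,1}>0$, then $d_{1,-1}=d_{-1,1}=0$, and $xy+1/(xy)$ decouples as above. The symmetry exchanges $(\infty,0)$ and $(0,\infty)$. So, up to sign, the classes of $\cY$ are $\frac12$ and $2S_0+\frac12$.

In both cases (iii) holds.

\smallskip\emph{Step 4: $a=1\neq b$.} By Lemmas~\ref{lem:crit} and \ref{lem:orbit}(1), we have $2\hat z_a\in\frac12+\Z$, and \eqref{eq:star} holds. As we have just seen, $\cY$ then has an element $\equiv\frac12$. At a point where $s_k$ is an integer $N$, the factor $U_k$ vanishes if $N$ is even, and $\cos(2\pi N\hat z_a)$ vanishes if $N$ is odd. So the terms of \eqref{eq:exp} that involve $\hat z_a$ have no poles on our interval.

Consequently, at a reduced fraction $\gamma=k/N$, the coefficient of $p^{2k}$ has a pole if $U_k\cos(2\pi N\hat z_b)\neq0$. If $b>0$, then $\hat z_b$ is not rational, by Lemma~\ref{lem:orbit}(1). Lemma~\ref{lem:adm}, applied to $\cY\cup\{4\hat z_b\}$, gives infinitely many poles. If $b=0$ and $d_{1,1}>0$, then $U_k\neq0$ means that $N$ is odd and $2NS_0\notin\frac12+\Z$. The cosine is then non-zero, and we again get infinitely many poles. By Lemma~\ref{lem:test}(1), we conclude that $b=0$ and $d_{1,1}=0$. This is (iii).
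\end{proof}

\begin{prop}\label{prop:suff}
If {\rm(i)}, {\rm(ii)} or {\rm(iii)} holds, then $Q(a,b,t)$ is differentially algebraic.
\end{prop}
\begin{proof}
Case (i) is Proposition~\ref{prop:known}, and case (ii) is case (i) for the reversed model. Assume that (iii) holds and (i) fails.

Let $\cD$ be the field of differentially algebraic functions of $t$. It contains $\tau,\gamma,z_a,z_b$ and the lifts of the base points, which are quotients of elliptic integrals. It also contains the Laurent coefficients, at these points, of functions on $E$. Write $H[z]$ for the constant term of the Laurent expansion of $H$ at $z$.

Let $H$ be elliptic with periods $\gamma,\tau$, with poles and polar coefficients in $\cD$. Then $H[z]-H[z']\in\cD$ for all $z,z'\in\cD$. Indeed, $H$ is a constant plus a combination of translates of the Weierstrass function $\zeta$ and its derivatives. These are differentially algebraic in the variable and the periods jointly, by the heat equation for theta functions (compare \cite[Section 6]{BBMR}).

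Put $F=r_x$ and $\delta_v(z)=v(-z)-v(z+\gamma)$. By \eqref{eq:r}, $F(z+\gamma)-F(z)=\delta_u(z)$. So the poles and polar coefficients of $F$ lie in $\cD$. The function $F(z+1)-F(z)$ has periods $\gamma,\tau$, and is odd about $-\frac12$. Hence, for $z\in\cD$, the class of $F[z]$ modulo $\cD$ depends only on $\pm z$ modulo $\Lambda+\gamma\Z$. By \eqref{eq:Qab}, it suffices to prove that $F[z_a]-F[z_b]\in\cD$.

Let $\sigma$ be the symmetry in (iii), so that $v=u\circ\sigma=1/u$. Write $u+v=f_1(x)+f_2(y)$, and view $f_1$ as a function of $z$. Then $\delta_u+\delta_v=f_1(z)-f_1(z+\gamma)$.

The antidiagonal symmetry has fixed points and conjugates $\iota_1$ to $\iota_2$. So it is $z\mapsto X-z$ with $2X-\gamma\in\Lambda$. One has $F(X-z-\gamma)-F(X-z)=v(z)-v(-z)$, and therefore
\[ H(z)=F(z)-F(X-z)-v(z)+f_1(z) \]
has periods $\gamma,\tau$. Since $H[X/2]\in\cD$, we get $F[z_a]-F[X-z_a]\in\cD$. Finally, $X-z_a\equiv\pm z_b$ because $ab=1$.

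The central symmetry is $z\mapsto z+h$, with $2h\in\Lambda$ and $h\notin\Lambda$. Here $H(z)=F(z)+F(z+h)+f_1(z)$ has periods $\gamma,\tau$. If $z+h\equiv-z$, then $H[z]-2F[z]\in\cD$. So it suffices to check this congruence for $z_a$ and $z_b$. It holds above $x=1$ and above $y=1$, where $\sigma$ exchanges the two points.

Suppose that $d_{1,1}=0$. The poles of $u$ lie in the orbit of $(\infty,\infty)$, and those of $v$ in the orbit of its image $(0,0)$. These orbits coincide, by Lemma~\ref{lem:dec}, since $u+v$ decouples and $u$ does not. As $h\not\equiv0$, it follows that $z+h\equiv-z$ on this orbit, which contains the points above $x=0$ and $y=0$.
\end{proof}

\subsection{Singular models}
Here $Q(0,0,t)=1/(1-d_{0,0}t)$. In place of the expansion at $t=1$, we use the companion $\cB$ of the series $\cA$ produced by the iterated kernel method of \cite{MR}.

\begin{prop}\label{prop:sing}
For a singular model and $a,b\geq0$ not both zero, $Q(a,b,t)$ is differentially transcendental.
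\end{prop}
\begin{proof}
\emph{Step 1: a formula.} Rescale so that $d_{1,-1}=d_{-1,1}=1$, and put $\lambda=1/t-d_{0,0}=2\cos\pi\gamma$. Small $t>0$ corresponds to large $\gamma\in i\R_{>0}$. The kernel curve is a conic in $(1/x,1/y)$, with parametrization
\[ 1/x=m_1+c\cos2\pi z,\qquad1/y=m_2+c\cos(2\pi z-\pi\gamma), \]
where
\[ m_1=\frac{2d_{0,1}+\lambda d_{1,0}}{\lambda^2-4},\quad m_2=\frac{2d_{1,0}+\lambda d_{0,1}}{\lambda^2-4},\quad c^2=4\,\frac{d_{1,1}(\lambda^2-4)+\lambda d_{0,1}d_{1,0}+d_{0,1}^2+d_{1,0}^2}{(\lambda^2-4)^2}. \]
Again $\iota_1(z)=-z$ and $\iota_2(z)=\gamma-z$. As $\gamma\to i\infty$, $c$ has the order of $\lambda^{-\kappa}$, with $\kappa\in\{1,\frac32,2\}$. We choose $z_a,z_b$ above $x=a$ and $y=b$ such that $z_a-\kappa\gamma/2$ and $z_b-(\kappa+1)\gamma/2$ are bounded. If $a$ or $b$ is zero, the terms that involve the corresponding point are omitted below.

For small $t$ and $z\in\{z_a,z_b\}$, the coordinates of the points $-z-n\gamma$ and $z+(n+1)\gamma$ are bounded and tend to $0$ geometrically with $n$. Evaluating \eqref{eq:kernel} at these points gives
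\[ F^1(x(z))=\sum_{n\geq0}\bigl[u(z+(n+1)\gamma)-u(-z-n\gamma)\bigr]. \]
Since $u$ vanishes at $\pm i\infty$, we have $u(z)=-2\pi i\sum\Res u(w)\varphi(z-w)$, where $w$ runs over the poles modulo $\Z$. Also $\varphi(-\xi)=-1-\varphi(\xi)$. Hence $K(a,b)Q(a,b)=ab-u(z_b)+f$, where $K(a,b)\neq0$ and
\[ f=\Psi(z_a)-\Psi(z_b),\qquad\Psi(z)=-2\pi i\sum\Res u(w)\bigl[\cA(z+\gamma-w)+\cA(z+w)\bigr]. \]
Assume that $f$ satisfies a non-trivial polynomial differential equation $P=0$.

\smallskip\emph{Step 2: from $\cA$ to $\cB$.} Continue $f$ down the imaginary axis to $\gamma=0$, avoiding the branch points of $z_a,z_b$. By the formulas above, for $z$ above a constant value of $x$, the function $\cos^22\pi z$ is even and holomorphic at $\gamma=0$, with value $0$ or $1$. The same holds for $z-\gamma/2$ and $y$. So $z_a,z_b$ and the poles $w$ are holomorphic at $\gamma=0$, with real values.

Thus $f$ is a finite sum of terms $\cA^{(d)}(\xi(\gamma))$, with coefficients meromorphic at $0$. As $\cA$ is $1$-periodic, we may shift each $\xi$ by an integer so that $\xi(0)\in[0,1)$. No $\xi$ is identically in $\Z+\gamma\Z$, because $z_a,z_b$ have branch points that the poles $w$ do not have (see Step 3). Let $h$ and $f^*$ be the sums obtained by replacing $\cA$ with $g$ and with $\cB$, so that $h=f+f^*$.

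By Lemma~\ref{lem:sine}(4), $f^*$ is $O(e^{-\epsilon/|\gamma|})$ for $\pi/3\leq\arg\gamma\leq2\pi/3$. By Lemma~\ref{lem:sine}(5), $h$ has polynomial growth for $|\arg\gamma|\leq2\pi/3$. The same bounds hold for their derivatives on smaller sectors. So, for large $M$ and $R$, the function $\gamma^MP(h)$ is bounded on the half-plane $\re(1/\gamma)\geq R$. As $P(f)=0$, it decays exponentially in $1/\gamma$ along one end of the boundary. Its logarithmic integral diverges, so it vanishes. Therefore $h$ is differentially algebraic, and so is $f^*=h-f$. We continue $f^*$ back along the same path.

\smallskip\emph{Step 3: monodromy.} For $a>0$, let $\lambda_a=\min_{y>0}S(a,y)-d_{0,0}$. Then $\lambda_a>2$, and $\lambda_a$ is the largest value of $\lambda$ at which the two points above $x=a$ meet. It is a square root branch point of $z_a$. Define $\lambda_b$ in the same way. By symmetry, we may assume that $a>0$, and that $b=0$ or $\lambda_b\leq\lambda_a$. Put $\epsilon=1$ if $b>0$ and $\lambda_b=\lambda_a$, and $\epsilon=0$ otherwise. Let $\gamma_a\in i\R_{>0}$ correspond to $\lambda_a$.

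Going down the vertical line to $\gamma_a$, around $\gamma_a$, and back, changes $z_a$ into $n-z_a$ for an integer $n$. For large $\im\gamma$ we have $z_a(\gamma+4)=z_a(\gamma)+2\kappa$. So the analogous loop around $\gamma_a+4$ changes $z_a$ into $n+4\kappa-z_a$. If $\epsilon=1$, the same holds for $z_b-\gamma/2$, with another integer $n$. If $\epsilon=0$, these loops fix $z_b$. They fix $\gamma$ and the poles $w$ in all cases.

Composing the loops, we see that the equation of $f^*$ still holds when $(z_a,z_b)$ is replaced with $(z_a-N,z_b-\epsilon N)$, for every $N\in4\kappa\N$. By Lemma~\ref{lem:sine}(4), the resulting function is a series $\sum\beta_ke(-kN/\gamma)$. So Lemma~\ref{lem:test} applies, with $\theta=0$. We take for $\Omega$ a neighborhood of a path, avoiding the branch points, that joins the region of large $\im\gamma$ to an interval $I\subset(0,1)$.

\smallskip\emph{Step 4: poles.} For $k\geq1$, the coefficient $\beta_k$ has denominator $1-e(k/\gamma)$. At a point $\gamma=k/N$ of $I$, its numerator is a non-zero multiple of
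\[ \bigl(e(Nz_a)-\epsilon e(Nz_b)\bigr)\sum\Res u(w)\cos2\pi Nw. \]
The proof of Lemma~\ref{lem:U} applies to the second factor. Shrinking $I$, we find that it is non-zero when $NY\notin\Z$ for all $Y\in\cY$, with $\cY$ defined as before.

Let $\gamma\to i\infty$. If $d_{1,1}>0$, then $P_0$ and $Q_0-\gamma/2$ are bounded. If $d_{1,1}=0<d_{1,0}d_{0,1}$, then $\cos2\pi P_0=-m_1/c$ has the order of $\lambda^{1/2}$, so $P_0=\pm\gamma/4+O(1)$. Also $z_a-z_b=-\gamma/2+O(1)$. Hence each rational element $\alpha\gamma+\beta$ of $\cY\cup\{z_a-z_b\}$ has $\alpha\in\frac12+\Z$, and the pair $(1,0)$ is admissible. By Lemma~\ref{lem:adm}(1), the $\beta_k$ have infinitely many poles in $I$. This contradicts Lemma~\ref{lem:test}(1).
\end{proof}

\subsection{The classification}
Propositions~\ref{prop:known}, \ref{prop:nec}, \ref{prop:suff}, \ref{prop:sing} and Theorem~\ref{thm:DF} together give our main result.

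\begin{thm}\label{thm:main}
Consider a model with non-negative weights, and let $a,b\geq0$.
\begin{enumerate}
\item In genus one, $Q(a,b,t)$ is $D$-finite if and only if the group of the walk is finite.
\item In genus one and with an infinite group, $Q(a,b,t)$ is differentially algebraic if and only if one of the conditions {\rm(i)}, {\rm(ii)}, {\rm(iii)} holds.
\item For a singular model, $Q(a,b,t)$ is differentially transcendental unless $(a,b)=(0,0)$.
\end{enumerate}
\end{thm}

\begin{cor}
For the $56$ unweighted models with infinite group, none of the series $Q(1,1,t)$, $Q(1,0,t)$, $Q(0,1,t)$ is $D$-finite. They are differentially algebraic for the nine decoupled models, and differentially transcendental for the other $47$. For the $51$ models of genus one, $Q(0,0,t)$ is differentially algebraic if and only if the model or its reverse is one of the nine.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:nec}, an unweighted model that satisfies (iii), but neither (i) nor (ii), is the simple walk, or the Gessel, Gouyou-Beauchamps, double Kreweras or double tandem model. All of these have a finite group \cite{BMM}.
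\end{proof}

\begin{rem}
Conditions (ii) and (iii) do occur without (i). In both examples below, the symmetry $(x,y)\mapsto(y,x)$ acts as $z\mapsto X-z$ with $2X-\gamma\in\Lambda$, so that $X\not\equiv0$.

For $S=x+1/x+y+1/y+1/(xy)$, the fraction $1/(xy)$ decouples. The fraction $xy$ does not, since $2P_0\equiv X$. So $Q(0,0,t)$ is differentially algebraic and $Q(1,1,t)$ is not.

For $S=x+1/x+y+1/y+2(xy+1/(xy))$, the group is infinite, because $\cos\pi\gamma=-2/3$ at the critical point \cite{FR}. The classes of $\cY$ are $\frac12$ and $X$, so $xy$ does not decouple. Yet $Q(a,1/a,t)$ is differentially algebraic for every $a>0$.
\end{rem}

\begin{rem}
Some restriction on $(a,b)$ is needed. The unweighted model with steps $(1,1)$, $(1,-1)$, $(0,-1)$, $(-1,0)$, $(-1,1)$ has an infinite group. However $F^1(-1)=F^2(-1)=0$, so $Q(-1,-1,t)=1/(1-t)$. Our proofs also use the positivity of the weights, and we make no claim for complex weights.
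\end{rem}

\appendix
\section{Special points of the kernel curve}\label{app}

The model is normalized and has genus one, and we use the coordinate $z$ of Section~\ref{ss:unif}. The blow-up of $\PP\times\PP$ at the eight base points is the relatively minimal elliptic surface with generic fiber $E$. For the facts used about such surfaces, see \cite[Chapters III--V]{Sil}.

\begin{lemma}\label{lem:strip}
Lift $R_0$ to $\cO_x$ and $S_0$ to $\cO_y$. If $d_{-1,-1}>0$, then $R_0\pm S_0\notin\gamma\Z+\tau\Z$. If $d_{-1,-1}=0<d_{-1,0}d_{0,-1}$, then $2z_0\notin\gamma\Z+\tau\Z$.
\end{lemma}
\begin{proof}
We claim that one of $\pm R_0$ lies in the strip $\Sigma=\{0\leq\re z\leq\gamma/2\}$. If $a_1\leq0$, then $\re R_0=0$. If $a_1>0$, it suffices to show that $x_*=x(\gamma/2)$ is not in $(0,\infty)$, for then $x$ vanishes on $[0,\gamma/2]$.

Suppose that $x_*\in(0,\infty)$, and let $y_*=y(\gamma/2)$. The point is not on the oval, so $y_*\leq0$. As $A_{-1}(x_*)\neq0$, we have $y_*<0$. Since $x_*$ is a double root of the kernel,
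\[ 1/t-B_0(y_*)=2B_1(y_*)x_*=2B_{-1}(y_*)/x_*. \]
The left side is at least $1/t-d_{0,0}>0$, and $B_{\pm1}(y_*)\leq d_{\pm1,0}$. Hence $1/t\leq d_{0,0}+2\sqrt{d_{1,0}d_{-1,0}}\leq1$, which is false. This proves the claim. By symmetry, one of $S_0$ and $\gamma-S_0$ lies in $\Sigma$.

Two points $z,z'$ of $\Sigma$ with $z\pm z'\in\gamma\Z+\tau\Z$ satisfy $z'\in\{z,-z,\gamma-z\}$ modulo $\tau$. So $R_0\pm S_0\in\gamma\Z+\tau\Z$ would give a point of $E$ with $x=y=0$, and $d_{-1,-1}$ would vanish. For a diagonal model, the same argument works modulo $\tau/2$.

In the second case, the two claims force $z_0\in\Sigma$. If $2z_0\in\gamma\Z+\tau\Z$, then $(0,0)$ is fixed by $\iota_1$ or $\iota_2$. This means that $d_{-1,0}d_{0,-1}=0$.
\end{proof}

\begin{lemma}\label{lem:trop}
Let $t\to0^+$. In {\rm(3)} and {\rm(4)}, assume that the two neighbors of each vanishing corner weight are positive.
\begin{enumerate}
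\item The function $\gamma$ has a rational limit. Hence it is not constant if the group is infinite.
\item If no corner weight vanishes, $(1,2)$ is admissible for $P_0\pm Q_0$, for $R_0\pm S_0$, and for $z_a\pm z_b$ when $ab>0$.
\item If exactly one corner weight vanishes, the rational elements among the differences of base points generate a cyclic group modulo $\Z+\gamma\Z$.
\item If $d_{-1,-1}$ and exactly one of $d_{1,-1},d_{-1,1}$ vanish, and $d_{1,1}>0$, then $(1,2)$ is admissible for $P_0\pm Q_0$ and $2z_0$.
\end{enumerate}
Here multiples of $\tau$ are disregarded.
\end{lemma}
\begin{proof}
The loop $\Gamma$ persists for complex $t$ with $|t|<1$, so its period is single-valued near $t=0$. Moreover $a_1,a_2\to0$ and $a_3,a_4\to\infty$, so $\tau\to0$. Thus $E$ is a Tate curve near $t=0$, with parameter $e(-1/\tau)$ and coordinate $e(-z/\tau)$. The fiber at $0$ is a cycle of $n$ curves, where $n$ is the valuation of the parameter. Number these curves consecutively. Taking valuations shows that, if two sections meet the curves $\nu$ and $\nu'$, their difference tends to $(\nu-\nu')/n$ modulo $1$. Since $\gamma=(Q_0-P_0)+(Q_1-P_1)$ modulo $\Lambda$, this proves (1).

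In the other cases, the cycle consists of the four lines $x=0$, $y=0$, $x=\infty$, $y=\infty$, and of one exceptional curve for each vanishing corner weight. A base point at a corner meets the exceptional curve, and any other base point meets its own line. For $a,b>0$, the point $z_a$ meets a line $y=0,\infty$, and $z_b$ meets a line $x=0,\infty$. Recall also that $P_0+Q_0$ equals $Q_0-P_1$ modulo $\Lambda$, and similarly for the other sums.

In (2), $n=4$ and $\gamma\to\frac12$, and the listed elements tend to $\frac14$ modulo $\frac12$. In (4), $n=6$ and $\gamma\to\frac12$, and they tend to $\pm\frac16$ modulo $\frac12$. If such an element is $\alpha\gamma+\beta$, then $\alpha+2\beta$ is twice its limit, so it is not an integer.

In (3), $n=5$ and $\gamma$ tends to $\frac25$ or $\frac35$. All the elements of the group have limits in $\frac15\Z$. If it were not cyclic, it would contain $1/\ell$ and $\gamma/\ell$ for some prime $\ell$. The first forces $\ell=5$, and the second is then impossible.
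\end{proof}

Assume now that the group is infinite, and put $\cT=\Q+\Q\gamma+\Q\tau$. The functions $1,\gamma,\tau$ are linearly independent over $\Q$. A difference of two points lies in $\cT$ if and only if a non-zero multiple of it is a multiple of $\gamma$ in the Jacobian of $E$. This property is invariant under the Galois group of $\overline{\C(t)}$ over $\C(t)$.

\begin{lemma}\label{lem:orbit}
Let $a>0$ and $b\geq0$. The following statements, and those obtained by exchanging $x$ and $y$, hold.
\begin{enumerate}
\item If $z_a\in\cT$, then $a=1$, $2z_a\in\frac12+\Lambda$, and the model is centrally symmetric.
\item If $a\neq1$ and $b=0$, then $z_a\pm z_b\notin\cT$.
\item Let $b>0$, and suppose that exactly one element $X$ of $\{z_a-z_b,z_a+z_b\}$ lies in $\cT$. Then $2X\in\gamma+\Lambda+2\gamma\Z$, and $S$ is invariant under $\sigma=(ay/b,bx/a)$ or $\sigma=(ab/y,ab/x)$. This map acts on $E$ as $z\mapsto X'-z$, with $X'\equiv X$.
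\item If $b>0$ and both elements lie in $\cT$, then $a=b=1$. The two elements are then congruent to $\gamma/2$ and $(1+\gamma)/2$, in some order, modulo $\Z+\gamma\Z+\frac\tau2\Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
The two points above $x=a$ are defined over a quadratic extension $L_a$ of $\C(t)$. It is ramified at the two points $1/t=A_0(a)\pm2\sqrt{A_1(a)A_{-1}(a)}$. The sign $+$ gives $t_a=1/\min_{y>0}S(a,y)$. We have $t_a\leq1$, with equality only for $a=1$. A loop around $t_a$ exchanges the two points. On the other hand, the elements of $\cT$ and the lifts of the base points are analytic on $(0,1)$. This proves (2), and also that $a=1$ in (1).

Automorphisms of $E$ over $\C(t)$ extend to the elliptic surface. The lines $x=a$ and $y=b$, for $a,b>0$, contain no base point, so they are full fibers of the maps $x$ and $y$ on that surface. Therefore, if an automorphism sends one such line to another, it transforms the corresponding coordinates by a M\"obius map with \emph{constant} coefficients.

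(1) The point $z_a$ lies on the oval, so $2z_a=\alpha\gamma+\beta$ modulo $\Lambda$. A loop around $t=1$ fixes this class, and also changes its sign. Hence $4z_a\in\Lambda$, and so $2z_a\in\frac12+\Lambda$.

The translation by $2z_a$ is defined over $\C(t)$ and preserves the line $x=1$. It thus acts on $x$ by a constant M\"obius map that fixes $1$ and is not the identity. This map permutes the $a_i$, which tend to $0$ and $\infty$ with $t$, so it is $x\mapsto1/x$. It follows that $(1-tA_0)^2-4t^2A_1A_{-1}$ is invariant under $x\mapsto1/x$. Hence so are $A_0$ and $A_1A_{-1}$.

The four roots in $\PP$ of the quadratic forms $xA_1$ and $xA_{-1}$ are different from $1$, so they form two pairs $\{r,1/r\}$. If each of $A_1,A_{-1}$ carries one pair, then $S(1/x,y)=S(x,y)$, and the group has order $4$. Otherwise $A_1(1/x)$ is proportional to $A_{-1}(x)$. They are equal, because $A_1(1)=A_{-1}(1)$ for a normalized model. This is the central symmetry.

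(3) Replacing $z_b$ with $\gamma-z_b$ if necessary, we may assume that $X=z_a+z_b$. If $L_a\neq L_b$, a Galois automorphism conjugates $z_b$ and fixes $z_a$, and then $z_a-z_b\in\cT$ as well. So $L_a=L_b$, and $t_a=t_b$.

A loop around $t_a$ sends $X$ to $\gamma-X$ modulo $\Lambda$. It also fixes $X$ modulo $\Lambda$. This is clear if $t_a<1$. If $t_a=1$, both points lie on the oval, so the coefficient of $\tau$ in $X$ is an integer, and the same conclusion holds. Hence $2X-\gamma\in\Lambda$.

The involution $\sigma(z)=X-z$ is therefore defined over $\C(t)$, and it exchanges the lines $x=a$ and $y=b$. So $\sigma(x,y)=(\mu(y),\mu^{-1}(x))$ for a constant M\"obius map $\mu$ with $\mu(b)=a$. Since $\sigma$ preserves every fiber, it preserves $S$. Since it preserves the fiber at $t=0$, the map $\mu$ preserves $\{0,\infty\}$. This leaves $\mu(y)=ay/b$ and $\mu(y)=ab/y$.

(4) Both $z_a$ and $z_b$ lie in $\cT$. By (1) and its symmetric version, $a=b=1$, and $2z_a$ and $2z_b-\gamma$ lie in $\frac12+\Lambda$. The assertion follows.
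\end{proof}

\end{document}
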